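\documentclass[a4paper,12pt,oneside]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem*{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Pro}{Proposition}
\newtheorem*{Cor}{Corollary}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\newcommand{\Cal}{\mathcal}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\VN}{\mathit{VN}}
\newcommand{\SL}{\mathit{SL}}
\newcommand{\QZ}{\mathit{QZ}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\nm}[1]{\lVert #1\rVert}
\newcommand{\ab}[1]{\lvert #1\rvert}

\begin{document}
\title{On multipliers and completely bounded multipliers -- the general case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{list}{}{\itemindent-5mm \labelwidth0pt \setlength{\leftmargin}{5mm}}
\item $G$ a locally compact group, $e$ its identity, $\lambda$ its left
regular representation.
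\item $A(G)$, $B(G)$ the Fourier and Fourier--Stieltjes algebras;
$\VN(G)=A(G)'$ the von Neumann algebra generated by $\lambda(G)$.
\item $M(A(G))$ the space of continuous functions $f$ with
$fA(G)\subseteq A(G)$. The dual of multiplication by $f$ is the
w*-continuous map $m_f$ on $\VN(G)$ with $m_f\lambda(x)=f(x)\lambda(x)$, and
$\nm f_M=\nm{m_f}$.
\item $M_0(A(G))$ those $f$ for which $m_f$ is completely bounded,
$\nm f_{M_0}=\nm{m_f}_{cb}$\,.
\item $\nm F_1,\nm F_2,\nm F_4$ the Schatten norms of a finite matrix $F$, and
$\nm F_S$ its norm as a Schur multiplier. Thus
$\nm F_S=\max\nm{D_\xi FD_\eta}_1$\,, where $\xi,\eta$ are unit vectors and
$D_\xi,D_\eta$ the corresponding diagonal matrices.
\item $\ab A$ the cardinality and $1_A$ the indicator function of a set $A$.
\end{list}

\medskip\noindent
Losert \cite{L} proved that $M(A(G))=M_0(A(G))$, with equal norms, when $G$ is
connected, has finite centre and is locally isomorphic to $\SL(2,\R)$. We
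determine all locally compact groups with this property.

\begin{Thm}
For a locally compact group $G$ the following are equivalent:
\begin{enumerate}
\item[(i)] $M(A(G))=M_0(A(G))$.
\item[(ii)] $M(A(G))=M_0(A(G))$ and $\nm f_M=\nm f_{M_0}$ for all
$f\in M(A(G))$.
\item[(iii)] Every open subgroup of $G$ that has open centre is amenable.
\end{enumerate}
\end{Thm}

\begin{Cor}
{\rm(a)} Statement {\rm(ii)} holds for all connected, and more generally all
almost connected, locally compact groups. It also holds for all groups without
an open abelian subgroup.

{\rm(b)} A discrete group $G$ satisfies $M(A(G))=M_0(A(G))$ if and only if it
is amenable.
\end{Cor}

Indeed, let $L$ be an open subgroup with open centre $Z$. Then $Z$ contains
the identity component of $G$. If $G$ is almost connected, $L/Z$ is therefore
compact and discrete, so $L$ is amenable. The other assertions are immediate.

Part (a) covers every connected Lie group, including the universal covering
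group of $\SL(2,\R)$, which was left open in \cite{L}. It also covers
$\SL(n,F)$ for every non-discrete local field $F$. A Lie group with abelian
identity component satisfies (iii) exactly when the centralizer of this
component is amenable. So equality holds for $\R^2\rtimes\SL(2,\Z)$ and fails
for $\R^2\times\SL(2,\Z)$. The theorem of \cite{L} also describes the
multipliers in terms of the $ax+b$\,-group and gives their behaviour at
infinity. Counterparts of these two statements for all non-compact simple Lie
groups with finite centre are given at the end.

For amenable $G$, both spaces are known to coincide with $B(G)$. Cowling and
Haagerup \cite{CH} obtained equality of the two norms for $K$--bi-invariant
functions when $G=KH$, with $K$ a compact and $H$ a closed amenable subgroup.
De~Canni\`ere and Haagerup \cite{DH} showed that $\nm f_{M_0}$ is the
multiplier norm of $f\otimes1$ on $G\times\mathit{SU}(2)$. In the opposite
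direction, Bo\.zejko \cite{B} found multipliers on free groups that are not
completely bounded (for radial examples see \cite{HSS}). This settles (b) for
groups containing $F_2$\,. The general statement (b), for countable groups, is
Conjecture~1 in Battseren's paper \cite{Ba}.

We use the standard description of $M_0(A(G))$ (\cite{BF}, \cite{CH}\,p.\,508).
A continuous function $f$ belongs to $M_0(A(G))$ if and only if the supremum
\begin{equation}\label{schur}
\sup\,\bigl\{\,\nm{(f(x_rx_s^{-1}))_{r,s}}_S:\ n\ge1,\
x_1,\dots,x_n\in G\,\bigr\}
\end{equation}
is finite, and then $\nm f_{M_0}$ equals this supremum. It is at most $1$
if and only if $f(y^{-1}x)=(P(x)\mid Q(y))$ for two maps $P,Q$ from $G$ to the
unit ball of a Hilbert space.

\bigskip\noindent
We turn to the {\sc proof} of the Theorem. The implication
(ii)$\Rightarrow$(i) is trivial.

For (iii)$\Rightarrow$(ii) we work, like \cite{L}, with {\bf ultraproducts}.
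Ours are indexed by the neighbourhoods of $e$, and no knowledge of the
unitary dual is needed. Choose an ultrafilter $\omega$ on the directed set of
open neighbourhoods $U$ of $e$ that contains all tails. Let $\Cal A$ be the
C*-algebra of bounded families $(T_U)$ in $\VN(G)$, modulo those with
$\lim_\omega\nm{T_U}=0$. We regard $\lambda(G)$ as a subset of $\Cal A$ by
taking constant families. The classes of families $(\lambda(y_U))$, $y_U\in G$,
form a group of unitaries. For distinct elements $t_1,\dots,t_k$ of this group,
\begin{equation}\label{ltwo}
\Bigl\lVert\sum c_jt_j\Bigr\rVert^2\ge\sum\ab{c_j}^2\qquad(c_j\in\C).
\end{equation}
For distinct elements of $\lambda(G)$ this is seen by applying the operator to
the indicator function of a small neighbourhood of $e$, and it passes to the
limit along~$\omega$.

Let $I$ be the subgroup given by the families with $\lim_\omega y_U=e$. Its
closed linear span $\Cal D$ is a unital C*-subalgebra of $\Cal A$. Both $I$ and
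$\Cal D$ are invariant under $\alpha_x(t)=\lambda(x)t\lambda(x)^*$, $x\in G$.
For $f\in M(A(G))$, applying $m_f$ in each coordinate gives a map
$\Phi\colon\Cal A\to\Cal A$ with $\nm\Phi\le\nm f_M$\,. As $f$ is continuous,
\begin{equation}\label{Phi}
\Phi(\lambda(x)d)=f(x)\,\lambda(x)d\qquad(x\in G,\ d\in\Cal D).
\end{equation}

Call $x_1,\dots,x_n\in G$ {\it admissible} if there are contractions
$v_r\in\lambda(x_r)\Cal D$, a state $\varphi$ of $\Cal A$ and an equivalence
relation $\sim$ on $\{1,\dots,n\}$ such that
\[
v_r^*v_s=0\quad\text{for }r\not\sim s,\qquad\qquad
\varphi(v_r^*v_s)=1\quad\text{for }r\sim s\,.
\]
The next lemma adapts the argument of Smith (\cite{S}\,Th.\,2.1) on bimodule
maps.

\begin{Lem}\label{adm}
If $x_1,\dots,x_n$ is admissible and $f\in M(A(G))$, then
$\nm{(f(x_rx_s^{-1}))}_S\le\nm f_M$\,.
\end{Lem}

\begin{proof}
Let $\Cal A$ act in the GNS representation of $\varphi$, with cyclic vector
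$\Omega$. The vector $\zeta_c=v_r\Omega$ depends only on the class $c$ of $r$,
and the $\zeta_c$ are orthonormal. Moreover $v_s^*\zeta_c=\Omega$ if $s\in c$,
and $v_s^*\zeta_c=0$ otherwise.

Take a matrix $(a_{rs})$ of norm at most $1$ and unit vectors
$\xi,\eta\in\C^n$. For $s\in c$ write $\xi_s=\beta_c\xi'_s$ and
$\eta_s=\gamma_c\eta'_s$\,, where $\beta_c,\gamma_c\ge0$ and
$\sum_{s\in c}\ab{\xi'_s}^2=\sum_{s\in c}\ab{\eta'_s}^2=1$. The operator
$\sum_s\ab{\xi'_s}^2v_sv_s^*$ is a sum of mutually orthogonal positive
contractions, one for each class, so it has norm at most $1$. The same is true
for $\eta'$. Hence
\[
T=\sum_{r,s}\overline{\eta'_r}\,v_r\,a_{rs}\,\xi'_s\,v_s^*
\]
is a product of a row, a square matrix and a column, each contractive, and
$\nm T\le1$. Since $v_rv_s^*\in\lambda(x_rx_s^{-1})\Cal D$, \eqref{Phi} gives
\[
\Bigl(\Phi(T)\sum_c\beta_c\zeta_c\Bigm|\sum_c\gamma_c\zeta_c\Bigr)
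=\sum_{r,s}f(x_rx_s^{-1})\,a_{rs}\,\xi_s\,\overline{\eta_r}\,.
\]
The left side has modulus at most $\nm f_M$\,.
\end{proof}

By \eqref{schur}, it remains to see that under (iii) every finite family is
admissible. There are two cases, and we begin with groups having {\bf no open
abelian subgroup}.

\begin{Lem}\label{irr}
If $G$ has no open abelian subgroup, then for every $n$ the algebra $\Cal D$
has an irreducible representation of dimension at least $n$ (possibly
infinite).
\end{Lem}

\begin{proof}
Put $m=n^2+1$. We claim that each $U$ contains elements $y_1,\dots,y_m$ with
$y_1\cdots y_m\ne y_{\sigma(1)}\cdots y_{\sigma(m)}$ for all permutations
$\sigma\ne\mathrm{id}$. Otherwise $U^m$ is covered by finitely many closed
sets, one for each $\sigma$, and one of them has an interior point
$(y_1,\dots,y_m)$. For this $\sigma$, let $k$ be the least index that is moved
and let $l=\sigma(k)>k$. Cancel the first $k-1$ factors and replace $y_k,y_l$
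by $sy_k,ty_l$\,. For certain fixed $a,b,c,d\in G$ and all $s,t$ in a
neighbourhood of $e$ we obtain
\[
sy_k\,a\,ty_l\,b=ty_l\,c\,sy_k\,d\,.
\]
Put $g=y_ka$, $h=y_lc$, and divide on the right by
$y_kay_lb=y_lcy_kd$. This gives $s\,(gtg^{-1})=t\,(hsh^{-1})$. The cases $s=e$
and $t=e$ show $gtg^{-1}=t$ and $hsh^{-1}=s$. So $st=ts$, and the neighbourhood
generates an open abelian subgroup. This proves the claim.

Choosing such elements for every $U$ defines $t_1,\dots,t_m\in I$. By
\eqref{ltwo}, the element
$\sum_\sigma\sgn(\sigma)\,t_{\sigma(1)}\cdots t_{\sigma(m)}$ is non-zero, so
some irreducible representation of $\Cal D$ does not annihilate it. But an
alternating $m$-linear map vanishes on every space of dimension at most $n^2$.
So this representation has dimension greater than $n$.
\end{proof}

We recall Kadison's transitivity theorem (\cite{D}\,2.8.3). Given finitely many
pairwise inequivalent irreducible representations of a unital C*-algebra, and
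in each of them a self-adjoint (resp.\ unitary) operator and a finite
dimensional subspace, there is a self-adjoint (resp.\ unitary) element of the
algebra that agrees with each operator on the given subspace.

\begin{Pro}\label{nonab}
If $G$ has no open abelian subgroup, every family $x_1,\dots,x_n$ is
admissible.
\end{Pro}

\begin{proof}
Let $\pi$ be as in Lemma \ref{irr} and put $\pi_r=\pi\circ\alpha_{x_r}^{-1}$.
Identify equivalent members of $\pi_1,\dots,\pi_n$ by unitary intertwiners with
one representative of their class. Since $\dim\pi\ge n$, we can choose a unit
vector $\xi_r$ in the space of each $\pi_r$ so that, after the identification,
vectors belonging to the same class are orthogonal. By transitivity there is a
self-adjoint $b\in\Cal D$ with $\pi_r(b)\xi_r=r\,\xi_r$ for all $r$. Functional
calculus applied to $b$ gives positive contractions $d_r\in\Cal D$ with
$\pi_r(d_r)\xi_r=\xi_r$ and $d_rd_s=0$ for $r\ne s$. Again by transitivity,
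there are unitaries $u_r\in\Cal D$ with $\pi(u_r)\xi_1=\xi_r$\,. Put
\[
v_r=d_r\lambda(x_r)u_r=\lambda(x_r)\,\alpha_{x_r}^{-1}(d_r)\,u_r\,.
\]
Then $v_r^*v_s=0$ for $r\ne s$, and $\pi(v_r^*v_r)\xi_1=\xi_1$\,. Take equality
for $\sim$\,, and for $\varphi$ any state extension of
$d\mapsto(\pi(d)\xi_1\mid\xi_1)$.
\end{proof}

In the second case $\Cal D$ is commutative, and we use the action of $G$ on its
{\bf characters}.

\begin{Pro}\label{abel}
If $G$ has an open abelian subgroup $O$ and satisfies {\rm(iii)}, every family
$x_1,\dots,x_n$ is admissible.
\end{Pro}

\begin{proof}
Let $\QZ$ be the subgroup of those elements of $G$ whose centralizer is open.
It is amenable as a discrete group. Indeed, for finite $E\subseteq\QZ$, the
centralizer $Z$ of $E$ in $O$ is an open central subgroup of the group $L$
generated by $E\cup Z$. By (iii), $L$ is amenable. Hence so is the discrete
group $L/Z$, and since $Z$ is abelian, $L$ is amenable as a discrete group.

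The group $I$ is abelian, commutes with $\lambda(\QZ)$ and meets it trivially.
So the discrete amenable group $\QZ\times I$ is embedded in $\Cal A$. By
\eqref{ltwo}, the coefficient of the identity extends to a state on its closed
linear span $\Cal B$, and the associated representation is the regular one. By
amenability, $\Cal B$ is therefore the full C*-algebra of $\QZ\times I$. In
particular $\Cal D=C(\widehat I\,)$, and every $\chi\in\widehat I$ extends to a
character of $\Cal B$ that equals $1$ on $\lambda(\QZ)$.

Let $g\notin\QZ$. The continuous map $y\mapsto gyg^{-1}y^{-1}$ is constant on
no neighbourhood of $e$, so it takes infinitely many values on each of them.
Hence the subgroup $\{\alpha_g(t)t^{-1}:t\in I\}$ of $I$ is infinite. Its
annihilator is the set of characters fixed by $\alpha_g$\,. This is a closed
subgroup of infinite index in the compact group $\widehat I$, so it has Haar
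measure zero.

Define $r\sim s$ by $x_r^{-1}x_s\in\QZ$. Choose $\chi\in\widehat I$ fixed by
none of the $\alpha_{x_r^{-1}x_s}$ with $r\not\sim s$. Then choose
$d\in C(\widehat I\,)$ with $0\le d\le1$, $d(\chi)=1$ and support so small that
$d\,\alpha_{x_r^{-1}x_s}(d)=0$ for $r\not\sim s$. Put $v_r=\lambda(x_r)d$. Then
$v_r^*v_s=0$ for $r\not\sim s$, and $v_r^*v_s=\lambda(x_r^{-1}x_s)d^2$ for
$r\sim s$. For $\varphi$ take a state extension of the character of $\Cal B$
defined by $\chi$.
\end{proof}

Lemma \ref{adm}, the two Propositions and \eqref{schur} prove
(iii)$\Rightarrow$(ii).

\bigskip
For (i)$\Rightarrow$(iii), assume that $L$ is a non-amenable open subgroup of
$G$ and that $Z$ is an open central subgroup of $L$. The discrete group
$\Gamma=L/Z$ is non-amenable. Replacing $L$ by a smaller group containing $Z$,
we may assume that $\Gamma$ is countable. We shall show that
$\nm{\cdot}_{M_0}/\nm{\cdot}_M$ is unbounded on $B(G)\setminus\{0\}$. By the
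open mapping theorem, this excludes (i).

The multipliers will be built from {\bf weights} on $\Gamma$. Until the end of
Proposition~\ref{gap}, $\lambda$ is the regular representation of $\Gamma$,
vectors are real and $A,B$ are finite subsets of $\Gamma$, except where stated
otherwise. Let $\Cal W$ be the set of non-zero, non-negative, positive definite
functions $w\in l^1(\Gamma)$. For $w\in\Cal W$ the operator $\lambda(w)$ is
positive. So is $(\lambda\otimes\lambda)(w)$, since $\lambda\otimes\lambda$ is
a multiple of $\lambda$. We write $\langle w,u\rangle=\sum_gw(g)u(g)$ and
\[
u_{\xi,\eta}(g)=(\lambda(g)\xi\mid\eta),\qquad\qquad
u_A(g)=\frac{\ab{gA\cap A}}{\ab A}\quad(A\ne\emptyset).
\]
Three quantities will be compared:
\[
N_1(w)=\sup_A\,\langle w,u_A\rangle,\quad
N_2(w)=\sup_A\,\langle w,u_A^2\rangle,\quad
N_2^*(w)=\sup_{\nm\xi=\nm\eta=1}\langle w,u_{\xi,\eta}^2\rangle .
\]
Clearly $0<w(e)\le N_2(w)\le N_1(w)<\infty$. Put
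$\nm\xi_w=\langle w,u_{\xi,\xi}^2\rangle^{1/4}$. The Cauchy--Schwarz inequality
for the two positive operators above gives
\begin{gather}
(\lambda(w)1_A\mid1_B)\le N_1(w)\,\ab A^{1/2}\ab B^{1/2},\label{cs1}\\
\langle w,u_{\xi,\eta}^2\rangle
=\bigl((\lambda\otimes\lambda)(w)\,\xi\otimes\xi\bigm|\eta\otimes\eta\bigr)
\le\nm\xi_w^2\,\nm\eta_w^2\,.\label{cs2}
\end{gather}
Expanding $u_{\xi+\eta,\xi+\eta}$ and using \eqref{cs2} and the triangle
inequality in $l^2(\Gamma,w)$, we see that
$\nm{\xi+\eta}_w\le\nm\xi_w+\nm\eta_w$\,. Note also that
$\nm{1_A}_w^4=\ab A^2\langle w,u_A^2\rangle$.

The next lemma is a quantitative special case of Pisier's theorem on random
signs (\cite{P}\,Th.\,0.1), which extends work of Varopoulos. Positive
definiteness allows a short direct proof.

\begin{Lem}\label{lower}
For $w\in\Cal W$ there are a finitely supported $f\colon\Gamma\to\C$ with
$\ab f^2\le w$ and a finite set $A'$ such that
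$\nm{(f(xy^{-1}))_{x,y\in A'}}_S\ge N_1(w)^{1/2}/23$.
\end{Lem}

\begin{proof}
Put $r=N_1(w)$ and choose $A$ with $\langle w,u_A\rangle\ge3r/4$. Let $B$ be the
set of $x\in A$ with $(\lambda(w)1_A)(x)>64r$, and let $A'=A\setminus B$. Then
$\ab B\le\ab A/64$, and by \eqref{cs1}
\[
(\lambda(w)1_{A'}\mid1_{A'})\ge(\lambda(w)1_A\mid1_A)-2(\lambda(w)1_A\mid1_B)
\ge r\ab A/2\,.
\]
For $g\in A'A'^{-1}$ put $f(g)=z_g\,w(g)^{1/2}$, where the $z_g$ are independent
and uniformly distributed on the unit circle. Put $f=0$ elsewhere. The matrix
$F=(f(xy^{-1}))_{x,y\in A'}$ has the form $\sum z_gF_g$\,, and
$\nm F_2^2=(\lambda(w)1_{A'}\mid1_{A'})$ does not depend on the $z_g$\,. The
matrices $\sum F_g^*F_g$ and $\sum F_gF_g^*$ are diagonal, with entries at most
$64r$ and trace $\nm F_2^2$\,. Hence
\[
\mathbb E\,\nm F_4^4\le\tr\Bigl(\bigl(\sum F_g^*F_g\bigr)^2\Bigr)
+\tr\Bigl(\bigl(\sum F_gF_g^*\bigr)^2\Bigr)\le128\,r\,\nm F_2^2\,.
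\]
Fix the $z_g$ so that $\nm F_4^4$ obeys this bound. H\"older's inequality
$\nm F_2^3\le\nm F_1\nm F_4^2$ gives
$\nm F_1\ge\nm F_2^2\,(128r)^{-1/2}\ge r^{1/2}\ab A/23$. Finally,
$\nm F_S\ge\nm F_1/\ab{A'}$.
\end{proof}

For a finitely supported $f\colon\Gamma\to\C$, let $\tilde f$ be its lift to
$L$, extended by $0$ to $G$. This is a linear combination of indicator
functions of cosets of the open subgroup $Z$, so $\tilde f\in B(G)$.

\begin{Lem}\label{upper}
If $\ab f^2\le w\in\Cal W$, then $\nm{\tilde f}_M\le N_2^*(w)^{1/2}$.
\end{Lem}

\begin{proof}
By Kaplansky's density theorem it suffices to estimate $m_{\tilde f}T$ for $T$
in the linear span of the left translations on $L^2(G)$. The function $1_L$ is
positive definite, so $m_{1_L}$ is contractive. As $\tilde f=\tilde f\,1_L$\,,
we may assume that $T$ involves only elements of $L$. Since $L^2(G)$ is a
multiple of the regular representation of $L$, we can then compute norms on
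$L^2(L)$.

Choose coset representatives $s_g$ ($g\in\Gamma$) and write
$T=\sum_{g,z}t(g,z)\lambda_L(s_gz)$, a finite sum over $\Gamma\times Z$. The
representatives and the Plancherel transform of $Z$ identify $L^2(L)$ with
$L^2(\widehat Z,l^2(\Gamma))$. There $T$ acts at $\chi\in\widehat Z$ by the
operator
\[
\delta_x\longmapsto\sum_gt_g(\chi)\,\chi(s_{gx}^{-1}s_gs_x)\,\delta_{gx}\,,
\qquad t_g(\chi)=\sum_zt(g,z)\chi(z).
\]
Applying $T$ to functions with values in $\C\delta_e$ and using the continuity
of the $t_g$\,, we get $\sum_g\ab{t_g(\chi)}^2\le\nm T^2$ for every $\chi$. The
operator $m_{\tilde f}T$ has the same form, with $f(g)t_g$ in place of $t_g$\,.
For complex unit vectors $\xi,\eta\in l^2(\Gamma)$, its matrix coefficient at
$\chi$ thus has modulus at most
\[
\sum_g\ab{f(g)}\,\ab{t_g(\chi)}\,u_{\ab\xi,\ab\eta}(g)
\le\nm T\,N_2^*(w)^{1/2}.\qedhere
\]
\end{proof}

\begin{Lem}\label{levels}
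$N_2^*(w)^{1/2}\le48\,\bigl(N_1(w)N_2(w)\bigr)^{1/4}$ for $w\in\Cal W$.
\end{Lem}

\begin{proof}
By \eqref{cs2} it is enough to bound $\nm\xi_w^2$\,, which is the norm of
$u_{\xi,\xi}$ in $l^2(\Gamma,w)$, for a finitely supported unit vector
$\xi\ge0$. For $k\in\Z$ put $A_k=\{x:2^{k-1}<\xi(x)\le2^k\}$ and
$c_k=2^k\ab{A_k}^{1/2}$. Then $\sum c_k^2\le4$ and
\[
u_{\xi,\xi}\le\sum_{j\in\Z}v_j\,,\qquad
v_j(g)=\sum_k2^{2k+j}\,\ab{gA_k\cap A_{k+j}}\,.
\]
Bounding the intersection by $\ab{A_{k+j}}$ for $j\ge0$ and by $\ab{A_k}$ for
$j<0$ gives $v_j\le4\cdot2^{-\ab j}$. Since $\sum_kc_kc_{k+j}\le4$,
\eqref{cs1} gives $\langle w,v_j\rangle\le4N_1(w)$. So the norm of $v_j$ in
$l^2(\Gamma,w)$ is at most $4\cdot2^{-\ab j/2}N_1(w)^{1/2}$. By \eqref{cs2} it
is also at most $4N_2(w)^{1/2}$. Take the geometric mean of the two bounds and
use $\sum_j2^{-\ab j/4}<12$.
\end{proof}

By \eqref{schur} and Lemmas \ref{lower}--\ref{levels}, every $w\in\Cal W$
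yields a non-zero $\tilde f\in B(G)$ with
\begin{equation}\label{ratio}
\frac{\nm{\tilde f}_{M_0}}{\nm{\tilde f}_M}\ge
\frac1{1104}\,\Bigl(\frac{N_1(w)}{N_2(w)}\Bigr)^{1/4}.
\end{equation}

To make the right side large we use a {\bf random walk} at its spectral radius.
Let $\mu$ be a symmetric probability measure on $\Gamma$ that charges every
point. Since $\Gamma$ is non-amenable, Kesten's theorem \cite{K} gives
$\nm{\lambda(\mu)}<1$. Put $p=\mu/\nm{\lambda(\mu)}$, so that
\[
\nm{\lambda(p)}=1,\qquad\qquad\sum_sp(s)>1\,.
\]
The truncated Green functions $\gamma_m=\sum_{k=0}^{2m}p^{*k}$ belong to
$\Cal W$, because $\sum_{k=0}^{2m}t^k>0$ for real $t$. The proof of the next
lemma combines the idea of Maz'ya's capacitary inequality with the IMS
localization formula, applied to the logarithm of an approximate eigenvector.

\begin{Lem}\label{green}
$\sup_mN_1(\gamma_m)=\infty$.
\end{Lem}

\begin{proof}
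Put $E(\eta)=((1-\lambda(p))\eta\mid\eta)\ge0$. The matrix of $\lambda(p)$ is
symmetric and non-negative and has norm $1$. So the infimum of $E(\xi)$ over
finitely supported unit vectors $\xi\ge0$ is $0$.

Suppose that $N_1(\gamma_m)\le R$ for all $m$. If $\nu$ is the spectral measure
of $\lambda(p)$ for the vector $1_A$\,, Fatou's lemma gives
$\int(1-t)^{-1}d\nu(t)\le R\ab A$. Thus $1_A=(1-\lambda(p))^{1/2}\zeta$ with
$\nm\zeta^2\le R\ab A$, and
\begin{equation}\label{cap}
(1_A\mid\eta)^2\le R\,\ab A\,E(\eta)\qquad(\eta\in l^2(\Gamma)).
\end{equation}
Let $\xi\ge0$ be a finitely supported unit vector. Fix $b\ge2$ and put
$\theta(t)=\max(0,1-\ab t/b)$. For $r\in\R$ define
\[
\eta_r(x)=\xi(x)\,\theta(\log\xi(x)-r),\qquad
A_r=\{x:\ee^r\le\xi(x)\le\ee^{r+1}\},
\]
with $\eta_r=0$ off the support of $\xi$. We have $\eta_r\ge\ee^r/2$ on $A_r$\,,
so \eqref{cap} gives $\ee^{2r}\ab{A_r}\le4R\,E(\eta_r)$. Integrating over $r$,
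\begin{equation}\label{int}
\frac{1-\ee^{-2}}2\le4R\int E(\eta_r)\,dr\,.
\end{equation}
On the other hand, $\int\theta^2=2b/3$ and $\int(\theta')^2=2/b$. Hence, for real
$\alpha,\beta$,
\[
\int\theta(\alpha-r)\theta(\beta-r)\,dr
=\frac{2b}3-\frac12\int\bigl(\theta(\alpha-r)-\theta(\beta-r)\bigr)^2dr
\ge\frac{2b}3-\frac{(\alpha-\beta)^2}b\,.
\]
For $s,t>0$ one has $st\,(\log s-\log t)^2\le(s-t)^2\le s^2+t^2$. Therefore
\begin{align*}
\int E(\eta_r)\,dr&\le\frac{2b}3\,E(\xi)
+\frac1b\sum_{x,y}p(xy^{-1})\bigl(\xi(x)^2+\xi(y)^2\bigr)\\
&=\frac{2b}3\,E(\xi)+\frac2b\sum_sp(s)\,.
\end{align*}
This is arbitrarily small if we choose first $b$ and then $\xi$, which
contradicts \eqref{int}.
\end{proof}

Next we sort the points of $\Gamma$ by the local shape of a positive
{\bf superharmonic function}. Translates of such functions are also the basis
of the proof that random walks on non-amenable groups are transient at the
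spectral radius (Guivarc'h; see \cite{W}\,\S7).

\begin{Lem}\label{types}
There are a compact Hausdorff space $X$, an action of $\Gamma$ on $X$ by
homeomorphisms without finite orbits, and an equivariant map
$\tau\colon\Gamma\to X$ with the following property. For disjoint closed sets
$Y,Y'\subseteq X$ there is a constant $c>0$ such that
\[
\langle\gamma_m\,,u_Au_B\rangle\le c
\]
for all $m$ and all non-empty finite $A\subseteq\tau^{-1}(Y)$,
$B\subseteq\tau^{-1}(Y')$.
\end{Lem}

\begin{proof}
Let $X$ be the set of functions $k\ge0$ on $\Gamma$ with $k(e)=1$ and
\[
\sum_sp(s)\,k(sx)\le k(x)\qquad(x\in\Gamma).
\]
They satisfy $p\le k\le1/p$. With Fatou's lemma, this shows that $X$ is compact
for pointwise convergence. To see that $X$ is non-empty, put
$k_t=\sum_{j\ge0}t^jp^{*j}$ for $0<t<1$. The series converges pointwise because
$\nm{\lambda(p)}=1$, and $t\sum_sp(s)k_t(sx)\le k_t(x)$. So
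$k_t/k_t(e)\le1/(tp)$, and any cluster point of $k_t/k_t(e)$ for $t\to1$ lies
in $X$. The group acts on $X$ by $(g\cdot k)(s)=k(sg)/k(g)$.

Suppose that $X_0$ is a finite orbit. Since $k(sg)=(g\cdot k)(s)\,k(g)$, the
geometric mean $\chi=\prod_{k\in X_0}k^{1/\ab{X_0}}$ is a homomorphism to the
positive reals. It is bounded by the arithmetic mean, so
$\sum p(s)\chi(s)\le1$. But $p$ is symmetric, so
\[
\sum_sp(s)\chi(s)=\sum_sp(s)\,\frac{\chi(s)+\chi(s)^{-1}}2\ge\sum_sp(s)>1\,,
\]
a contradiction.

Fix $h\in X$ and put $\tau(x)=x\cdot h$. The function
\[
\Delta(k,k')=\frac12\sum_sp(s)\bigl(k(s)^{1/2}-k'(s)^{1/2}\bigr)^2
\]
is lower semicontinuous on $X\times X$ and strictly positive off the diagonal.
Hence $\Delta\ge\delta$ on $Y\times Y'$ for some $\delta>0$. Also
$\sum_sp(s)(k(s)k'(s))^{1/2}\le1-\Delta(k,k')$.

For non-negative functions $F$ on $\Gamma\times\Gamma$ put
$\Pi F(x,y)=\sum_sp(s)F(sx,sy)$. On $l^2(\Gamma\times\Gamma)$ this is the
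operator $(\lambda\otimes\lambda)(p)$. For $\Psi(x,y)=(h(x)h(y))^{1/2}$ we get
\[
\Pi\Psi(x,y)\le\bigl(1-\Delta(\tau(x),\tau(y))\bigr)\,\Psi(x,y),
\]
and so $\delta\,1_{A\times B}\Psi\le\Psi-\Pi\Psi$. Apply $\Pi^j$ and sum over
$j$. The right side telescopes, giving
\[
\sum_{j=0}^{2m}\Pi^j(1_{A\times B}\Psi)\le\Psi/\delta\,.
\]
By the Schur test with the weight $\Psi$, the compression of
$\sum_{j=0}^{2m}\Pi^j=(\lambda\otimes\lambda)(\gamma_m)$ to $l^2(A\times B)$ has
norm at most $1/\delta$. Its quadratic form at the constant unit vector is
$\langle\gamma_m\,,u_Au_B\rangle$.
\end{proof}

The last step is to {\bf localize} $\gamma_m$ near one point of $X$ and to add
up translates.

\begin{Pro}\label{gap}
$N_1/N_2$ is unbounded on $\Cal W$.
\end{Pro}

\begin{proof}
Assume that $N_1\le CN_2$ on $\Cal W$. For $Y\subseteq X$ let $\kappa(Y)$ be
the supremum of
\[
\langle\gamma_m\,,u_A^2\rangle^{1/4}=\nm{1_A}_{\gamma_m}\,\ab A^{-1/2}
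\]
over all $m$ and all non-empty finite $A\subseteq\tau^{-1}(Y)$, with
$\sup\emptyset=0$. By the triangle inequality for $\nm\cdot_{\gamma_m}$\,,
$\kappa$ is finitely subadditive. By our assumption and Lemma \ref{green},
$\kappa(X)=\infty$. Since $X$ is compact, there is a point $k_0$ such that
$\kappa(Y)=\infty$ for every neighbourhood $Y$ of $k_0$\,.

Fix an integer $n>16C$. The orbit of $k_0$ is infinite. So there are
$g_1,\dots,g_n\in\Gamma$ and an open neighbourhood $V$ of $k_0$ for which the
sets $g_jV$ are pairwise disjoint. Let $Y\subseteq V$ be a closed neighbourhood
of $k_0$\,, and let $c$ be the constant of Lemma \ref{types} for $Y$ and
$X\setminus V$. Choose $m$ and $A\subseteq\tau^{-1}(Y)$ with
$\langle\gamma_m\,,u_A^2\rangle\ge n^2c$. The pointwise product
$w=\gamma_mu_A$ belongs to $\Cal W$, and
\begin{equation}\label{loc}
N_1(w)\ge n^2c\,,\qquad\qquad
\nm{1_B}_w^2\le c^{1/2}\ab B\quad\text{if }B\cap\tau^{-1}(V)=\emptyset .
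\end{equation}
The second inequality follows from
$\langle w,u_B^2\rangle\le\langle w,u_B\rangle=\langle\gamma_m\,,u_Au_B\rangle$.
Now put
\[
W=\sum_{i,j=1}^n\delta_{g_i}*w*\delta_{g_j^{-1}}\in\Cal W .
\]

Given a finite set $A'$, let $B=\bigcup_jg_jA'$. Then $\ab B\le n\ab{A'}$ and
\[
(\lambda(W)1_B\mid1_B)=\sum_{i,j}(\lambda(w)1_{g_j^{-1}B}\mid1_{g_i^{-1}B})
\ge n^2\,(\lambda(w)1_{A'}\mid1_{A'}).
\]
Hence $N_1(W)\ge nN_1(w)$.

To estimate $N_2(W)$, let $B$ be any finite set. By \eqref{cs2},
\[
\nm{1_B}_W^4=\sum_{i,j}
\bigl\langle w,\bigl(u_{1_{g_j^{-1}B}\,,\,1_{g_i^{-1}B}}\bigr)^2\bigr\rangle
\le\Bigl(\sum_j\nm{1_{g_j^{-1}B}}_w^2\Bigr)^2 .
\]
Split $g_j^{-1}B$ into $B_j=g_j^{-1}B\cap\tau^{-1}(V)$ and the remainder
$B'_j$\,. The sets $g_jB_j=B\cap\tau^{-1}(g_jV)$ are disjoint, so
$\sum_j\ab{B_j}\le\ab B$. With \eqref{loc} and $N_2\le N_1$ we obtain
\begin{align*}
\nm{1_B}_W^2&\le2\sum_j\nm{1_{B_j}}_w^2+2\sum_j\nm{1_{B'_j}}_w^2\\
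&\le2N_2(w)^{1/2}\ab B+2n\,c^{1/2}\ab B\le4N_1(w)^{1/2}\ab B .
\end{align*}
Thus $N_2(W)\le16N_1(w)$. Altogether
$nN_1(w)\le N_1(W)\le CN_2(W)\le16\,CN_1(w)$, contrary to the choice of $n$.
\end{proof}

Proposition \ref{gap} and \eqref{ratio} prove (i)$\Rightarrow$(iii). The proof
of the Theorem is complete.

\bigskip
We return to {\bf simple Lie groups}. Part (a) below takes the place of the
matrix description in \cite{L}, and part (b) extends the last assertion of the
theorem there. Once the two multiplier norms are known to agree, the arguments
are of a standard kind.

\begin{Cor}
Let $G$ be a connected non-compact simple Lie group with finite centre, and let
$G=HK$ be an Iwasawa decomposition, with $H$ solvable and $K$ compact.

{\rm(a)} A continuous function $f$ belongs to $M(A(G))$ with $\nm f_M\le1$ if
and only if there are a continuous unitary representation $\pi$ of $H$ and maps
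$P,Q$ from $K$ to the unit ball of its Hilbert space such that
\[
f(k'^{-1}hk)=(\pi(h)P(k)\mid Q(k'))\qquad(h\in H,\ k,k'\in K).
\]

{\rm(b)} For every $f\in M(A(G))$ the limit $c=\lim_{x\to\infty}f(x)$ exists,
and $\nm f_M=\nm{f-c}_M+\ab c$.
\end{Cor}

\begin{proof}
(a) Given such $\pi,P,Q$, put $P(hk)=\pi(h)P(k)$ and $Q(hk)=\pi(h)Q(k)$. Then
$f(y^{-1}x)=(P(x)\mid Q(y))$, so $\nm f_M\le\nm f_{M_0}\le1$.

Conversely, if $\nm f_M\le1$, the Theorem provides such a factorization with
$P,Q$ defined on $G$. The inner products of all the vectors $P(x),Q(y)$ form a
positive definite kernel on two disjoint copies of $G$. Average it over left
translations by $H$, using an invariant mean on the discrete solvable group
$H$. This does not change the entries $f(y^{-1}x)$. So we may assume that
$P(hx)=\pi(h)P(x)$ and $Q(hy)=\pi(h)Q(y)$ for a unitary representation $\pi$ of
the discrete group $H$. Project $Q$ to the closed span of $P(G)$, and then $P$
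to the closed span of the new $Q(G)$. After restricting $\pi$ to this last
space, both families are total. Since
$(\pi(h)P(x)\mid Q(y))=f(y^{-1}hx)$, $\pi$ is now continuous.

(b) By the Theorem, $f\in M_0(A(G))$, so $f$ is weakly almost periodic
\cite{X}. By Veech's theorem \cite{Ve}, every weakly almost periodic function
on $G$ has a limit at infinity. It remains to show
$\nm f_{M_0}\ge\nm{f-c}_{M_0}+\ab c$.

Take $x_1,\dots,x_n\in G$ and unit vectors $\xi,\eta\in\C^n$. Put
$F=(f(x_rx_s^{-1})-c)$, and let $J_n$ be the $n\times n$ matrix with all entries
$1$. Choose $z_1,\dots,z_m$ with $z_kz_l^{-1}$ outside a large compact set for
$k\ne l$. The matrix in \eqref{schur} for the points $x_rz_k$ is then as close
as we wish to $F\otimes\mathrm{Id}_m+c\,J_n\otimes J_m$\,. Test its Schur norm
with $\xi$ and $\eta$, each tensored with the constant unit vector of $\C^m$,
and diagonalize $J_m$\,. This gives
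\[
\nm f_{M_0}\ge\frac{m-1}m\,\nm{D_\xi FD_\eta}_1
+\Bigl\lVert\frac1m\,D_\xi FD_\eta+c\,D_\xi J_nD_\eta\Bigr\rVert_1 .
\]
For $m\to\infty$ the right side tends to $\nm{D_\xi FD_\eta}_1+\ab c$. Take the
supremum over all choices and apply \eqref{schur}.
\end{proof}

\end{document}
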